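\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\frf}{\mathfrak{f}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\zm}{\zeta^{\mathfrak{m}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sha}{Sha}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title[FMZVs and cyclotomic fields]{Finite multiple zeta values and the arithmetic of cyclotomic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

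\begin{document}
\maketitle

\begin{abstract}
We give finite multiple zeta values (FMZVs) a meaning in the arithmetic of $\bQ(\mu_p)$. We prove a reciprocity law which expresses the McCallum--Sharifi cup product of two cyclotomic units, at an irregular prime, as a Bernoulli number times a $p$-adic multiple zeta value modulo $p$. We also prove a non-abelian Herbrand--Ribet theorem: in bounded weight and for large $p$, the $p$-class field tower of $\bQ(\mu_p)$ has a presentation whose relations have the FMZVs as coefficients. As an application, one harmonic sum of weight $8$ decides whether a cup product vanishes when $p$ divides $B_{p-3}$ or $B_{p-5}$.
\end{abstract}

\tableofcontents

\section{Introduction}

Congruences among multiple harmonic sums were first studied systematically by Hoffman \cite{H} and Zhao \cite{Z}. Kaneko and Zagier then collected the residues at all primes into one object, by means of the $\bQ$-algebra $\cA:=\prod_p\bF_p\big/\bigoplus_p\bF_p$.

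\begin{definition}[\cite{KZ}]
For positive integers $k_1,\ldots,k_r$, put
$$
H_p(k_1,\ldots,k_r):=\sum_{0<n_1<\cdots<n_r<p}\frac{1}{n_1^{k_1}\cdots n_r^{k_r}}\in\bF_p .
$$
The element $\zeta_\cA(k_1,\ldots,k_r):=(H_p(k_1,\ldots,k_r))_p$ of $\cA$ is a finite multiple zeta value of weight $k_1+\cdots+k_r$.
\end{definition}

Most work on FMZVs is about the relations they satisfy. For example, Kamano \cite{K} and Ono \cite{O} reduce large families of sums to FMZVs and obtain relations from their symmetries. For the present state of the Kaneko--Zagier conjecture, which predicts all relations, see Rosen \cite{R} and Seki \cite{Se}.

We ask instead what the values measure. The answer is classical in one case. For odd $k\geq3$ we have $\zeta_\cA(1,k-1)=(B_{p-k})_p$. By the theorems of Herbrand and Ribet \cite{Ri,W}, the Bernoulli number $B_{p-k}$ is divisible by $p$ exactly when the $k$-th eigenspace of the $p$-class group of $\bQ(\mu_p)$ is non-zero. From weight $8$ on there are FMZVs, such as $\zeta_\cA(1,1,6)$, which are not expected to be polynomials in these Bernoulli numbers. In this paper we show that they govern the non-abelian part of the same theory.

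Let $\frf$ be the free Lie ring on $\sigma_3,\sigma_5,\sigma_7,\ldots$, where $\sigma_k$ has weight $k$. Let $U$ be the pro-unipotent group over $\bQ$ of group-like series in these letters. By \cite{DG,B1}, the ring of motivic multiple zeta values modulo $\zm(2)$ is the affine ring $\mathcal{O}(U)$. We fix the generators so that $\zm(k)$ is the coefficient of $\sigma_k$.

\begin{definition}
We write
$$
\Phi_p=\sum_{r\geq0}\ \sum_{a_1,\ldots,a_r}z_p(a_1,\ldots,a_r)\,\sigma_{a_1}\cdots\sigma_{a_r}\in U(\bQ_p)
$$
for the point given by Deligne's $p$-adic multiple zeta values, and $\varphi_k$ for the component of weight $k$ of $\log\Phi_p$.
\end{definition}

Each coefficient is $p$-integral for large $p$. The resulting elements $Z(a_1,\ldots,a_r)\in\cA$ span the same $\bQ$-vector space as the FMZVs of the same weight (see \textbf{(F2)} in Section \ref{basic}). For instance,
\begin{equation}\label{wt8}
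Z(k)=\Bigl(\frac{B_{p-k}}{k}\Bigr)_p,\qquad \zeta_\cA(1,1,6)=-5Z(3,5)-3Z(5,3).
\end{equation}
The numbers $z_p(a,b)$ do not depend on the choice of generators, because two choices of $\sigma_k$ differ by Lie words of length at least $3$.

Let $p$ be an odd prime, $\xi$ a primitive $p$-th root of unity, and $K:=\bQ(\xi)$. Let $G$ be the Galois group of the maximal extension of $\bQ$ unramified outside $p$ and $\infty$. We fix a decomposition map from $G_p:=\Gal(\overline{\bQ}_p/\bQ_p)$ to $G$.

\begin{definition}
For odd $k$ with $3\leq k\leq p-2$, let $\kappa_k\in H^1(G,\bF_p(k))$ be the class whose restriction to $K$ is the Kummer character of
$$
\eta_k:=\prod_{j=1}^{p-1}(1-\xi^j)^{j^{k-1}} .
$$
If $p\mid B_{p-a}$, then $\kappa_a$ is trivial on $G_p$. In this case we write
$$
\langle\kappa_a,\ \cdot\ \rangle : H^2(G,\bF_p(1-a))\longrightarrow\bF_p
$$
for the Poitou--Tate pairing with $\kappa_a$, which is recalled in \eqref{PT}.
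\end{definition}

The cup products $\kappa_b\cup\kappa_c$ are the values of the pairing of McCallum and Sharifi \cite{MS}. They are the quadratic coefficients of the relations in the maximal pro-$p$ Galois group of $K$ unramified outside $p$. The ones considered here are trivial at every place, so norm residue symbols do not detect them. Our first main theorem computes them.

\begin{theorem}\label{mt1}
Let $a,b,c\geq3$ be odd integers such that $p=a+b+c$ is a prime. Suppose that $p\mid B_{p-a}$ and $p\nmid B_{p-c}$. Then $z_p(a,b)\in\bZ_p$, and
$$
\langle\kappa_a,\kappa_b\cup\kappa_c\rangle\equiv\pm\,(a-1)!\,(b-1)!\,(c-1)!\;B_{p-c}\;z_p(a,b)\pmod p .
$$
\end{theorem}

Our second main theorem involves all FMZVs at once.

\begin{definition}
An extension $E/K$ has \emph{weight at most $n$} if the following conditions hold.
\begin{enumerate}
\item $E/\bQ$ is finite, Galois, and unramified outside $p$ and $\infty$.
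\item Every element of $P:=\Gal(E/K)$ has order dividing $p$.
\item Each quotient of the lower central series of $P$ is, as a $\Gal(K/\bQ)$-module, a sum of modules $\bF_p(k)$ with $2\leq k\leq n$.
\end{enumerate}
\end{definition}

Let $\frf_n$ be the quotient of $\frf$ by its part of weight greater than $n$. For a nilpotent Lie algebra $\frh$ over $\bF_p$ of class less than $p$, let $\exp\frh$ be the group defined by the Campbell--Hausdorff formula.

\begin{theorem}\label{mt2}
Let $n\geq3$, and let $p$ be sufficiently large in terms of $n$. Then $K$ has a largest extension $L_n$ of weight at most $n$. There is an isomorphism
$$
\Gal(L_n/K)\cong\exp(\frf_n\otimes\bF_p)
$$
under which the inertia group of a prime above $p$ corresponds to the Lie subalgebra generated by $\varphi_3,\ldots,\varphi_n$. Consequently, the largest unramified extension of $K$ of weight at most $n$ has Galois group
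$$
\exp\bigl((\frf_n\otimes\bF_p)/(\varphi_3,\ldots,\varphi_n)\bigr).
$$
\end{theorem}

For odd $k$ we have $\varphi_k\equiv(B_{p-k}/k)\sigma_k$ modulo $p$ and commutators. Hence the abelianization of the last assertion is the Herbrand--Ribet theorem in this range.

The closest earlier work is the following. With $\bQ_p$-coefficients, the relation between the $p$-adic periods of mixed Tate motives and their Galois realizations is due to Chatzistamatiou and \"Unver \cite{CU}; see also Asai \cite{A}. The freeness of $\Gal(L_n/K)$ is a consequence of known results of Deligne, Goncharov, Brown and Soul\'e, and the new part of Theorem \ref{mt2} is the description of inertia. The idea of cupping a non-abelian cochain with a global class to get a reciprocity law was used for elliptic curves by Kim \cite{Ki}. Sharifi \cite{Sh} and Fukaya and Kato \cite{FK} relate the cup products to $L$-values of cusp forms. We know of no earlier formula for them in terms of multiple zeta values.

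These theorems do not settle the Kaneko--Zagier conjecture, and they do not show that any FMZV is non-zero in $\cA$. We have not determined the sign in Theorem \ref{mt1}, or an explicit lower bound for $p$ in Theorem \ref{mt2}.

\section{Basic properties of the series $\Phi_p$}\label{basic}

In this section, we first state the known results that we use and work out the example of weight $8$. We then prove three propositions. The first computes some global cohomology groups. The second compares $\Phi_p$ with the action of $G_p$ modulo $p$. The third evaluates a local cup product.

Let $\chi$ be the cyclotomic character. We fix a generator $(\xi_m)_m$ of $\bZ_p(1)$ with $\xi_1=\xi$, and use it to identify $\bZ_p(k)$ with $\bZ_p$ on which Galois acts by $\chi^k$.

\begin{description}
\item[(F1)] (\cite{DG,CU,Ol,F}) A mixed Tate motive $M$ over $\bZ$ is the same as a finite-dimensional graded $\frf\otimes\bQ$-module $\omega(M)=\bigoplus_k\omega_k$. The motive $\bQ(k)$ has degree $k$. The $p$-adic realization $M_p$ is a representation of $G$, crystalline at $p$. We have $D_{\mathrm{cris}}(M_p)=\omega(M)\otimes\bQ_p$. Its Hodge filtration is $F^{-k}=\bigoplus_{j\leq k}\omega_j\otimes\bQ_p$, and its Frobenius $\phi$ equals $p^{-k}\Phi_p$ on $\omega_k$.

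\item[(F2)] (\cite{J,C,Y}; see also \cite[Section 2]{Se}) Put
$$
\zm_S(k_1,\ldots,k_r):=\sum_{i=0}^r(-1)^{k_{i+1}+\cdots+k_r}\zm(k_1,\ldots,k_i)\,\zm(k_r,\ldots,k_{i+1})\in\mathcal{O}(U).
$$
Either regularization gives the same element, and these elements span $\mathcal{O}(U)$. If $p$ exceeds the weight by at least $2$, the value at $\Phi_p$ lies in $\bZ_p$ and reduces to $H_p(k_1,\ldots,k_r)$. In particular $z_p(k)\equiv B_{p-k}/k\pmod p$ for odd $k$ with $3\leq k\leq p-2$.

\item[(F3)] (\cite{D,I}) Let $k$ be odd, $3\leq k\leq p-2$. Consider the motive with basis $v_0,v_k$ and $\sigma_kv_0=v_k$. Its class in $H^1(G,\bQ_p(k))$ is Soul\'e's cyclotomic class divided by $\pm(k-1)!(1-p^{k-1})$. Thus it comes from a class in $H^1(G,\bZ_p(k))$ which reduces to $\pm\kappa_k/(k-1)!$.

\item[(F4)] (\cite{FL}, \cite[Section 4]{BK}) Let $n\leq p-2$. The Fontaine--Laffaille modules $(D,F^i,\phi_i)$ over $\bZ_p$ with $F^{-n}=D$ and $F^1=0$ form an abelian category, in which morphisms are strict for $F$. There is an exact, fully faithful covariant functor $T$ from it to $\bZ_p[G_p]$-modules, and its image is closed under subobjects. For a crystalline representation $V$ in this range, $T$ gives a bijection from the strongly divisible lattices of $D_{\mathrm{cris}}(V)$, with $\phi_i=p^{-i}\phi$, to the $G_p$-stable lattices of $V$. The standard lattice of $D_{\mathrm{cris}}(\bQ_p(k))$ corresponds to $\bZ_p(k)$.

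\item[(F5)] (\cite[Theorem 2.1, Lemma 4.5]{BK}) For $2\leq w\leq p-2$, let $e_w\in H^1(G_p,\bZ_p(w))$ be the class of $T(D)$, where
$$
D=\bZ_pv_0\oplus\bZ_pv_w,\quad F^0=F^{1-w}=\bZ_pv_0,\quad \phi v_0=v_0+v_w,\quad \phi v_w=p^{-w}v_w .
$$
Up to sign, $e_w$ is the Bloch--Kato exponential of $(1-p^{-w})^{-1}$. Let $(u_m)_m$ be a norm-compatible system of units of the fields $\bQ_p(\xi_m)$, with Coleman series $g$. Then the value of $e_w$ on its Artin symbol is
$$
\pm\frac{1}{(w-1)!}\Bigl(\frac{d}{dt}\Bigr)^{w}\log g(e^t-1)\Big|_{t=0}.
$$
\end{description}

\begin{example}\label{ex8}
We check the second formula in \eqref{wt8}, working in $\mathcal{O}(U)$ with the harmonic regularization. Since $\zm(1)=\zm(6)=\zm(8)=0$, the harmonic product gives
$$
\zm_S(1,1,6)=\zm(1,1,6)+\zm(6,1,1)=2\zm(1,1,6)+\zm(1,7)+\zm(2,6).
$$
Put $\Pi:=\zm(3)\zm(5)$. The double shuffle relations give
$$
\zm(1,1,6)=-3\Pi,\qquad\zm(1,7)=-\Pi,\qquad\zm(2,6)=2\Pi-\tfrac25\zm(3,5).
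$$
The element $\zm(3,5)$ is $-5$ times the coefficient of $\sigma_5\sigma_3$ \cite{B2}. As $\Phi_p$ is group-like, $z_p(3)z_p(5)=z_p(3,5)+z_p(5,3)$. By \textbf{(F2)}, for $p\geq11$ we obtain
$$
H_p(1,1,6)\equiv-5z_p(3)z_p(5)+2z_p(5,3)=-5z_p(3,5)-3z_p(5,3)\pmod p .
$$
\end{example}

Let $C$ be the $p$-part of the class group of $K$. A superscript $(i)$ denotes the eigenspace for the $i$-th power of the Teichm\"uller character.

\begin{proposition}\label{H1}
Let $2\leq k\leq p-2$.
\begin{enumerate}
\item If $k$ is even and $p\nmid B_k$, then $H^1(G,\bF_p(k))$ and $H^1(G,\bQ_p/\bZ_p(k))$ vanish.
\item If $k$ is odd, then $\kappa_k\neq0$ if and only if $C^{(1-k)}=0$. In that case $H^1(G,\bF_p(k))=\bF_p\kappa_k$. For fixed $k$, this holds for all large $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal{E}$ be the group of $p$-units of $K$. By Kummer theory there is an exact sequence
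$$
0\to(\mathcal{E}/\mathcal{E}^p)^{(1-k)}\to H^1(G,\bF_p(k))\to C[p]^{(1-k)}\to0 .
$$
In case (i) the left term vanishes, since the odd part of $\mathcal{E}/\mathcal{E}^p$ is $\mu_p$. The right term vanishes by Herbrand's theorem. The group $H^1(G,\bF_p(k))$ maps onto the $p$-torsion of the $p$-primary group $H^1(G,\bQ_p/\bZ_p(k))$, so the latter vanishes too.

In case (ii) the left term has dimension $1$. The index of the cyclotomic units in this eigenspace of the units is $\#C^{(1-k)}$ \cite[Theorem 15.7]{W}. Hence $\eta_k$ is a $p$-th power exactly when $C^{(1-k)}\neq0$. The last assertion is a theorem of Soul\'e \cite{So}.
\end{proof}

Choose an element $\tau$ of the inertia group of $G_p$ which has profinite order prime to $p$ and for which $\chi(\tau)$ has order $p-1$. It acts with finite order on every $p$-adic representation. Suppose that $M$ has its degrees in $[0,n]$, where $n\leq p-2$. The numbers $\chi(\tau)^k$ for $0\leq k\leq n$ are distinct modulo $p$. So the eigenspaces of $\tau$ split the weight filtration, and they give an identification
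\begin{equation}\label{split}
M_p=\omega(M)\otimes\bQ_p .
\end{equation}
For the same reason, a $\tau$-stable lattice is graded, and so is a $\tau$-stable subspace of its reduction. Through \eqref{split} and \textbf{(F1)}, both $G$ and $\Phi_p$ act on $\omega(M)\otimes\bQ_p$.

The next proposition is the key to both main theorems.

\begin{proposition}\label{compare}
Let $M$ be as above, and let $\Lambda=\bigoplus_k\Lambda_k$ be a $G_p$-stable lattice in $\omega(M)\otimes\bQ_p$.
\begin{enumerate}
\item $\Lambda$ is stable under $\Phi_p$.
\item A graded subspace $N$ of $\Lambda/p\Lambda$ is stable under $G_p$ if and only if it is stable under $\Phi_p$.
\item Suppose that $N$ is stable, and that the quotient by $N$ has a basis $v_0,v_w$ of degrees $0$ and $w\geq2$, with $\Phi_pv_0=v_0+zv_w$. Then the class of this quotient in $H^1(G_p,\bF_p(w))$ is $z\,e_w$.
\end{enumerate}
\end{proposition}

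\begin{proof}
Let $D\subset\omega(M)\otimes\bQ_p$ be the strongly divisible lattice with $T(D)=\Lambda$. Put $W_k:=\bigoplus_{j\geq k}\omega_j\otimes\bQ_p$. Then $D\cap W_k$ is a subobject of $D$, and $T(D\cap W_k)=\Lambda\cap W_k$. By exactness and the last sentence of \textbf{(F4)}, the quotient $(D\cap W_k)/(D\cap W_{k+1})$ is $\Lambda_k$, and it equals its own $F^{-k}$. By strictness,
$$
D\cap W_k\cap F^{-k}=D\cap(\omega_k\otimes\bQ_p)
$$
maps onto this quotient. Hence $D$ is graded, and $D=\bigoplus_k\Lambda_k$. On $\Lambda_k$ the map $\phi_{-k}$ is $\Phi_p$, which proves (i).

On $D/pD$, the map $\phi_{-k}$ is $\Phi_p$ in degree $k$ and is zero in lower degrees. Therefore a graded $\Phi_p$-stable subspace is a subobject. Conversely, every subobject is graded by the strictness argument above, and is then $\Phi_p$-stable. For a subobject $N$, the subspace $T(N)$ of $\Lambda/p\Lambda$ is graded because it is $\tau$-stable. By exactness it has the same graded pieces for the weight filtration as $N$. So $T(N)=N$. Every $G_p$-stable subspace has the form $T(N)$, which proves (ii).

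In (iii), the quotient is $T$ of the corresponding quotient of $D/pD$. The latter is the push-out, along multiplication by $z$ on $\bF_pv_w$, of the reduction of the module in \textbf{(F5)}. Since $T$ is exact and linear, the class is $z\,e_w$.
\end{proof}

Let $\inv:H^2(G_p,\bF_p(1))\to\bF_p$ be the invariant map.

\begin{proposition}\label{local}
Let $w$ be even with $2\leq w\leq p-3$, and put $c:=p-w$. Then
$$
\inv(e_w\cup\kappa_c)\equiv\pm(c-1)!\,B_w\pmod p .
$$
\end{proposition}

\begin{proof}
Restriction to $\bQ_p(\xi)$ multiplies invariants by $p-1\equiv-1$. By local class field theory, the left side is therefore, up to sign, the value of $e_w\bmod p$ on the Artin symbol of $\eta_c$. Since $\sum_{j=1}^{p-1}j^{c-1}\equiv0\pmod p$, the element $\eta_c$ agrees up to $p$-th powers with the first term of the norm-compatible system
$$
u_m:=\prod_{j=1}^{p-1}\Bigl(\frac{\xi_m^j-1}{\xi_m-1}\Bigr)^{j^{c-1}} .
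$$
The $w$-th derivative of $\log\bigl((e^{jt}-1)/(e^t-1)\bigr)$ at $t=0$ is $(j^w-1)B_w/w$. So \textbf{(F5)} gives the value
$$
\pm\frac{B_w}{w!}\sum_{j=1}^{p-1}j^{c-1}(j^w-1).
$$
The sum is $-1$ modulo $p$, because $c-1+w=p-1$. Wilson's theorem gives $w!\,(c-1)!\equiv-1\pmod p$, and the formula follows.
\end{proof}

\section{Proof of the main theorems}

In this section, we apply Proposition \ref{compare} to two motives. For Theorem \ref{mt1} we use a motive of rank $3$. The corner entry of its Galois representation trivializes $\kappa_a\cup\kappa_b$ globally, and on $G_p$ it is measured by $z_p(a,b)$. For Theorem \ref{mt2} we use the truncated regular representation of $\frf$.

We first recall the Poitou--Tate pairing \cite[Chapter I, Theorem 4.10]{M}. Let $a$ be odd with $3\leq a\leq p-2$. Let $\Sha^1(\bF_p(a))$ be the group of classes in $H^1(G,\bF_p(a))$ which are trivial on $G_p$. Represent such a class by a cocycle $\alpha$ which vanishes identically on $G_p$. Let $\theta$ be a $2$-cocycle of $G$ with values in $\bF_p(1-a)$. Since $H^3(G,\bF_p(1))=0$, we can write $\alpha\cup\theta=d\varepsilon$. The restriction of $\varepsilon$ to $G_p$ is then a cocycle, and up to a sign convention
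\begin{equation}\label{PT}
\langle\alpha,\theta\rangle=\inv(\varepsilon|_{G_p}).
\end{equation}
Local duality gives $H^2(G_p,\bF_p(1-a))=0$. Hence \eqref{PT} is a perfect pairing between $\Sha^1(\bF_p(a))$ and the whole group $H^2(G,\bF_p(1-a))$.

Let $a,b\geq3$ be odd, and put $w:=a+b$. Let $M_{a,b}$ be the motive with basis $v_w,v_b,v_0$, graded by the subscripts, on which
$$
\sigma_bv_0=v_b,\qquad\sigma_av_b=v_w,
$$
and on which the generators act by zero in all other cases. Thus
\begin{equation}\label{PhiM}
\Phi_pv_0=v_0+z_p(b)v_b+z_p(a,b)v_w,\qquad\Phi_pv_b=v_b+z_p(a)v_w .
\end{equation}
Suppose that $w\leq p-3$. Under \eqref{split}, the group $G$ acts by matrices
$$
\begin{pmatrix}\chi^w&\chi^b\alpha&\gamma\\0&\chi^b&\beta\\0&0&1\end{pmatrix},\qquad\alpha(\tau)=\beta(\tau)=\gamma(\tau)=0 .
$$
Multiplying two such matrices, we see that $\alpha$ and $\beta$ are cocycles with values in $\bQ_p(a)$ and $\bQ_p(b)$, and that the cochain $\gamma$ with values in $\bQ_p(w)$ satisfies
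\begin{equation}\label{dgamma}
d\gamma=-\alpha\cup\beta .
\end{equation}

\begin{proposition}\label{integral}
Suppose that $w\leq p-3$ and $p\nmid B_w$. Then $\alpha,\beta,\gamma$ take values in $\bZ_p$, and $z_p(a,b)\in\bZ_p$. Modulo $p$, the classes of $\alpha$ and $\beta$ are $\pm\kappa_a/(a-1)!$ and $\pm\kappa_b/(b-1)!$.
\end{proposition}

\begin{proof}
For $0<k<p-1$ the number $\chi(\tau)^k-1$ is a $p$-adic unit. So a class with values in $\bZ_p(k)$, $\bQ_p(k)$ or $\bQ_p/\bZ_p(k)$ contains exactly one cocycle which vanishes at $\tau$. Together with \textbf{(F3)}, this proves the assertions on $\alpha$ and $\beta$.

By \eqref{dgamma}, the cochain $\gamma\bmod\bZ_p$ is now a cocycle with values in $\bQ_p/\bZ_p(w)$. It vanishes at $\tau$, and its class is zero by Proposition \ref{H1} (i). Hence it is zero. Thus the lattice spanned by $v_w,v_b,v_0$ is $G$-stable. By Proposition \ref{compare} (i) and \eqref{PhiM}, we obtain $z_p(a,b)\in\bZ_p$.
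\end{proof}

\begin{proof}[Proof of Theorem \ref{mt1}]
We have $w=p-c$, so Proposition \ref{integral} applies. From now on we reduce $\alpha,\beta,\gamma$ and the lattice modulo $p$.

Since $p\mid B_{p-a}$, we have $z_p(a)\equiv0$. By \eqref{PhiM}, the line $\bF_pv_b$ is stable under $\Phi_p$. By Proposition \ref{compare} (ii) it is stable under $G_p$. This means that $\alpha$ vanishes identically on $G_p$. Therefore $\gamma|_{G_p}$ is a cocycle, and it represents the class of the quotient by this line. Proposition \ref{compare} (iii) and \eqref{PhiM} give
$$
[\gamma|_{G_p}]=z_p(a,b)\,e_w\quad\text{in }H^1(G_p,\bF_p(w)).
$$

Choose a cocycle representing $\kappa_c$, and denote it by the same symbol. As $b+c\equiv1-a\pmod{p-1}$, the cocycle $\beta\cup\kappa_c$ has values in $\bF_p(1-a)$. By \eqref{dgamma},
$$
\alpha\cup(\beta\cup\kappa_c)=d(-\gamma\cup\kappa_c).
$$
So we may take $\varepsilon=-\gamma\cup\kappa_c$ in \eqref{PT}. Using Proposition \ref{local}, we obtain
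$$
\langle\alpha,\beta\cup\kappa_c\rangle=-z_p(a,b)\inv(e_w\cup\kappa_c)=\pm(c-1)!\,B_{p-c}\,z_p(a,b).
$$
Finally, $\kappa_a=\pm(a-1)!\,[\alpha]$ and $\kappa_b=\pm(b-1)!\,[\beta]$, which gives the stated formula.
\end{proof}

We turn to Theorem \ref{mt2}. Let $A$ be the quotient of the free ring $\bZ\langle\sigma_3,\sigma_5,\ldots\rangle$ by its part of weight greater than $n$. It contains $\frf_n$ as a direct summand. Let $M$ be the motive with $\omega(M)=A\otimes\bQ$, on which $\frf$ acts by left multiplication. We use the Lazard correspondence between groups of exponent $p$ and Lie algebras over $\bF_p$, both of class less than $p$.

\begin{proposition}\label{free}
Let $p$ be sufficiently large. Then the lattice $A\otimes\bZ_p$ of $M_p$ is $G$-stable. On $A\otimes\bF_p$, the subgroup $G_K\subset G$ fixing $K$ acts by left multiplication, through a surjection
$$
G_K\longrightarrow\exp(\frf_n\otimes\bF_p).
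$$
The field $L_n$ cut out by this surjection is the largest extension of $K$ of weight at most $n$.
\end{proposition}

\begin{proof}
We take $p\geq2n+2$, and so large that the conclusions of Proposition \ref{H1} hold for $2\leq k\leq n$.

Consider the motives whose Betti realization has a lattice with Galois-stable $p$-adic completion for every $p$. This class is closed under sums, tensor products, duals and subquotients. It contains the truncated group algebras of the fundamental group of $\mathbb{P}^1\setminus\{0,1,\infty\}$. By Brown's theorem \cite{B1} it therefore contains $M$. The graded pieces of such a lattice agree with those of $A$ at all but finitely many primes. A $\tau$-stable lattice is graded under \eqref{split}. Hence $A\otimes\bZ_p$ is $G$-stable for large $p$.

By the Tannakian formalism, there is an identification of $M_p$ with $A\otimes\bQ_p$, equal to the identity on graded pieces, under which $G$ acts through the image of $(U\rtimes\mathbb{G}_m)(\bQ_p)$. The image of $\tau$ is semisimple, so after conjugation by $U(\bQ_p)$ it lies in $\mathbb{G}_m$. The identification is then \eqref{split}. Thus $g\in G$ acts in degree $k$ by $x\mapsto\chi(g)^ku(g)x$, where $u(g)$ is a group-like element of $A\otimes\bZ_p$. Since $p>n$, we have $\log u(g)\in\frf_n\otimes\bZ_p$.

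Modulo $p$, the map $u$ is a homomorphism on $G_K$. Its image is normalized by $\tau$, so it is $\exp\frh$ for a graded subalgebra $\frh$. For odd $k$ with $3\leq k\leq n$, the coefficient of $\sigma_k$ in $u$ is a non-zero multiple of $\kappa_k$ by \textbf{(F3)}, and $\kappa_k$ is non-zero on $G_K$. Hence $\frh$ maps onto the abelianization of $\frf_n\otimes\bF_p$, and so $\frh=\frf_n\otimes\bF_p$. It is clear that $L_n/K$ has weight at most $n$.

Let $E/K$ have weight at most $n$. The same is then true of $EL_n/K$, so we may assume $E\supset L_n$. Let $\gr^iP$ be the $i$-th quotient of the lower central series of $P=\Gal(E/K)$. It is a quotient of $\gr^1P\otimes\gr^{i-1}P$. A sum of two weights is at most $2n<p-1$, so weights add as integers. By induction, the weights of $\gr^iP$ lie in $[2i,n]$. Thus $P$ has class less than $p$, and $\tau$ grades $\log P$ by the integers in $[2,n]$. The number of its generators of weight $k$ is at most $\dim H^1(G,\bF_p(k))$. By Proposition \ref{H1}, it follows that $\log P$ is a quotient of $\frf_n\otimes\bF_p$. Hence $[E:K]\leq[L_n:K]$, and $E=L_n$.
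\end{proof}

\begin{proof}[Proof of Theorem \ref{mt2}]
Let $\mathfrak{d}\supset\mathfrak{i}$ be the subalgebras of $\frf_n\otimes\bF_p$ corresponding to the decomposition and inertia groups in $\Gal(L_n/K)$ of our chosen prime. Both are normalized by $\tau$, so both are graded. Since $\tau$ lies in the inertia group of $G_p$, it acts trivially on $\mathfrak{d}/\mathfrak{i}$. All degrees lie in $[3,n]$, so $\mathfrak{d}=\mathfrak{i}$.

By Proposition \ref{compare} (i), the image of $\Phi_p$ lies in $A\otimes\bZ_p$. Let $\frh\subset\frf_n\otimes\bF_p$ be the Lie subalgebra generated by $\varphi_3,\ldots,\varphi_n$. For a graded Lie subalgebra $\mathfrak{s}$ of $\frf_n\otimes\bF_p$, let $R(\mathfrak{s})$ be the unital subring of $A\otimes\bF_p$ which it generates.

The group $G_p$ acts on $A\otimes\bF_p$ through $\tau$ and $\exp\mathfrak{d}$. So the smallest graded $G_p$-stable subspace containing $1$ is $R(\mathfrak{d})$. A graded subspace is stable under $\Phi_p$ if and only if it is stable under each homogeneous component of $\log\Phi_p$. So the smallest graded $\Phi_p$-stable subspace containing $1$ is $R(\frh)$. By Proposition \ref{compare} (ii), we conclude that $R(\mathfrak{d})=R(\frh)$.

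The Poincar\'e--Birkhoff--Witt theorem gives $R(\mathfrak{s})\cap(\frf_n\otimes\bF_p)=\mathfrak{s}$ for every graded Lie subalgebra $\mathfrak{s}$. Therefore $\mathfrak{i}=\mathfrak{d}=\frh$.

Finally, $K$ has only one prime above $p$. So the inertia groups in $\Gal(L_n/K)$ are all conjugate, and together they generate the subgroup corresponding to the ideal generated by $\frh$. The quotient by this subgroup is the Galois group of the largest unramified subextension.
\end{proof}

\section{Applications to irregular primes}

In this last section, we draw consequences in both directions, from zeta values to cyclotomic fields and back. The first is a criterion for Vandiver's conjecture and for the surjectivity conjecture of \cite{MS} in a given eigenspace.

\begin{corollary}\label{criterion}
Under the assumptions of Theorem \ref{mt1}, the following are equivalent.
\begin{enumerate}
\item $z_p(a,b)\not\equiv0\pmod p$.
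\item $C^{(1-a)}=0$ and $\kappa_b\cup\kappa_c\neq0$.
\end{enumerate}
When they hold, $\kappa_b\cup\kappa_c$ generates $H^2(G,\bF_p(1-a))$.
\end{corollary}

\begin{proof}
By Theorem \ref{mt1}, condition (i) says that $\langle\kappa_a,\kappa_b\cup\kappa_c\rangle\neq0$. This implies (ii) by Proposition \ref{H1} (ii). Conversely, suppose that $C^{(1-a)}=0$. Then $\kappa_a$ is a basis of $\Sha^1(\bF_p(a))$ by the same proposition. As \eqref{PT} is perfect, $\langle\kappa_a,\cdot\rangle$ is an isomorphism. This gives the remaining assertions.
\end{proof}

The antisymmetry of the cup product gives a congruence between values of the different weights $p-c$ and $p-b$.

\begin{corollary}
Let $a,b,c\geq3$ be odd with $a+b+c=p$. If $p\mid B_{p-a}$ and $p\nmid B_{p-b}B_{p-c}$, then
$$
B_{p-c}\,z_p(a,b)\equiv\pm B_{p-b}\,z_p(a,c)\pmod p .
$$
\end{corollary}

\begin{proof}
Apply Theorem \ref{mt1} to $(a,b,c)$ and to $(a,c,b)$, and use $\kappa_b\cup\kappa_c=-\kappa_c\cup\kappa_b$.
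\end{proof}

In weight $8$ the reciprocity law involves only one harmonic sum.

\begin{corollary}\label{cor8}
Let $\{a,b\}=\{3,5\}$, and let $p\geq11$ divide $B_{p-a}$. Then
$$
\langle\kappa_a,\kappa_b\cup\kappa_{p-8}\rangle=\pm\frac{1}{50400}\sum_{0<l<m<n<p}\frac{1}{l\,m\,n^6}\quad\text{in }\bF_p .
$$
\end{corollary}

\begin{proof}
Since $B_8=-1/30$, Theorem \ref{mt1} applies with $c=p-8$. By Proposition \ref{integral}, both $z_p(3,5)$ and $z_p(5,3)$ are integral. Their sum $z_p(3)z_p(5)$ is divisible by $p$. So Example \ref{ex8} gives $H_p(1,1,6)\equiv\pm2z_p(a,b)$. We have $(c-1)!\equiv-1/8!$, and $2!\,4!/(8!\cdot30\cdot2)=1/50400$.
\end{proof}

Kurihara \cite{Ku} proved that $C^{(-2)}=0$. Hence, for every Wolstenholme prime $p$, that is, whenever $p\mid B_{p-3}$, the product $\kappa_5\cup\kappa_{p-8}$ vanishes if and only if $H_p(1,1,6)=0$.

\begin{example}
The prime $37$ divides $B_{32}$, and direct summation gives $H_{37}(1,1,6)=7$. By Corollary \ref{cor8}, we have $\kappa_3\cup\kappa_{29}\neq0$. McCallum and Sharifi \cite{MS} proved the non-triviality of their pairing for $p=37$ by a computer calculation in a number field of degree $37$.
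\end{example}

Theorem \ref{mt2} gives a meaning to the simultaneous vanishing of FMZVs.

\begin{corollary}
Let $n\geq3$, and let $p$ be sufficiently large. The sums $H_p(k_1,\ldots,k_r)$ of positive weight at most $n$ all vanish if and only if $L_n/K$ is unramified. Moreover, $K$ has a non-abelian unramified extension of weight at most $8$ if and only if
$$
B_{p-3}\equiv B_{p-5}\equiv H_p(1,1,6)\equiv0\pmod p .
$$
\end{corollary}

\begin{proof}
By \textbf{(F2)}, for large $p$ the vanishing of all these sums is equivalent to $\varphi_3\equiv\cdots\equiv\varphi_n\equiv0$. This gives the first assertion. The Lie ring $\frf_8$ has the basis $\sigma_3,\sigma_5,\sigma_7,[\sigma_3,\sigma_5]$. By Example \ref{ex8},
$$
\varphi_8=\tfrac12\bigl(z_p(3,5)-z_p(5,3)\bigr)[\sigma_3,\sigma_5]\equiv-\tfrac12\bigl(H_p(1,1,6)+4z_p(3)z_p(5)\bigr)[\sigma_3,\sigma_5].
$$
The quotient in Theorem \ref{mt2} is non-abelian exactly when $\varphi_3\equiv\varphi_5\equiv\varphi_8\equiv0$, which gives the second.
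\end{proof}

\begin{remark}
Sharifi \cite{Sh} conjectured that, for a fixed irregular index $p-a$, the cup products $\kappa_b\cup\kappa_c$ are proportional to normalized critical $L$-values of a cusp form of weight $p-a$ congruent to the Eisenstein series. Fukaya and Kato \cite{FK} proved this under additional hypotheses. Wherever it holds, Theorem \ref{mt1} identifies these $L$-values modulo $p$ with the numbers $z_p(a,b)$, up to signs, a common scalar and the explicit factors in the theorem.
\end{remark}

\end{document}
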